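\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\G}{\mathbf G}
\newcommand{\W}{\mathbf W}
\newcommand{\PP}{\mathbf P}
\newcommand{\LL}{\mathbf L}
\newcommand{\Prism}{\mathbf{\Delta}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\m}{\mathfrak m}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\LT}{\mathrm{LT}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\et}{\textup{\'et}}
\newcommand{\Hb}{\overline H}
\newcommand{\wt}{\widetilde}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
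\newtheorem{cor}[equation]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem*{conj*}{Conjecture}
\newtheorem*{rmk*}{Remark}
\setlist{leftmargin=*}

\title[Exotic Picard groups and chromatic vanishing]{Exotic Picard groups and chromatic vanishing\protect\\ via prismatic cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For $p>h+1$, we prove that the exotic $K(h)$-local Picard group $\kappa_h$ is zero if and only if $2p-2>(h-1)^2$, and we compute it when $h^2<4p-3$. In particular $\kappa_h=0$ when $2p-1=h^2$, which answers a question of Culver and Zhang. We also prove the Chromatic Vanishing Conjecture in all degrees when $p>h$, and we disprove it at height $4$ and prime $2$. The positive results come from comparing the prismatic cohomology of Lubin--Tate space with the \'etale cohomology of Drinfeld space.
\end{abstract}
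\maketitle
\setcounter{section}{-1}

\section{Introduction}
\subsection{Statement of main results}
An invertible $K(h)$-local spectrum is exotic if its Morava module is that of the sphere. Such spectra form a group $\kappa_h$, which vanishes at large primes:

\begin{thm*}[{\cite[Proposition 7.5]{HMS}}]
If $(p-1)\nmid h$ and $2p-1>h^2$, then $\kappa_h=0$.
\end{thm*}

Culver and Zhang \cite{CZ} examined the boundary case $2p-1=h^2$. They showed that the Smith--Toda complex $V(h-2)$, when it exists, detects no exotic element, and they asked whether $\kappa_h=0$. Our first result answers this and finds the exact point where exotic elements appear.

\begin{thm*}[A, Theorem \ref{thm:A}]
Let $p>h+1$, and let $n(h,p)$ be the number of subsets of $\{1,3,\dots,2h-3\}$ with sum $2p-2$. There is a surjection $\kappa_h\to(\Z/p)^{n(h,p)}$, which is bijective if $h^2<4p-3$. Moreover,
\[\kappa_h=0\iff 2p-2>(h-1)^2.\]
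In particular,
\begin{enumerate}
\item $\kappa_h=0$ whenever $2p-1=h^2$, for example at height $3$ and prime $5$;
\item $\kappa_5\ne0$ at $p=7$, and $\kappa_6\cong\Z/p$ at $p=11$ and $13$.
\end{enumerate}
\end{thm*}

To our knowledge, no exotic elements were previously known when $(p-1)\nmid h$. The same method applies to the following conjecture, stated in \cite[Conjecture 1.1.4]{BGH}. We use the formulation of \cite{CZ}.

\begin{conj*}[Chromatic Vanishing Conjecture]
For all $h$ and $p$, the inclusion $\W\to\pi_0(E_h)$ and its reduction modulo $p$ induce isomorphisms on the continuous cohomology and homology of $\G_h$.
\end{conj*}

It is known for $h\le2$ (see \cite{BGH,CZ}). When $(p-1)\nmid h$, Culver and Zhang proved it in homological degree $0$ modulo $(p,u_1,\dots,u_{h-2})$. Barthel--Schlank--Stapleton--Weinstein \cite{BSSW} proved it up to bounded torsion in each cohomological degree. A recent preprint \cite{OAI1} shows that the groups $H^s(\G_h;\pi_t(E_h)/p)$ are finite. For $p>h+1$, the cohomology with constant coefficients was computed by Dotto--Le Hung \cite{DLH}, after work of Kang--Salch \cite{KS} at larger primes.

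\begin{thm*}[B, Theorem \ref{thm:B}, Proposition \ref{prop:border}]
The Chromatic Vanishing Conjecture holds when $p>h$. Given the finiteness theorem of \cite{OAI1}, it also holds when $p=h$.
\end{thm*}

No other result here depends on \cite{OAI1}. Some restriction on the prime is necessary:

\begin{thm*}[C, Theorem \ref{thm:C}]
The Chromatic Vanishing Conjecture is false at height $4$ and prime $2$.
\end{thm*}

\begin{rmk*}
We do not decide the conjecture for the other pairs with $p<h$. We do not treat $\kappa_h$ for $p\le h+1$, and we do not determine its order when $h^2\ge4p-3$.
\end{rmk*}

\subsection{General strategy}
Write $d=h-1$. We deduce each of the following statements from the one after it.
\begin{enumerate}[label=\Roman*.]
\item Theorem A.
\item $H^*(\G_h;\pi_{2p-2}(E_h))$ is additively $\alpha_1\cdot\Lambda_{\F_p}(x_1,x_3,\dots,x_{2h-3})$, and it is generated by $\alpha_1$ over $H^*(\G_h;\Z_p)$.
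\item The Gross--Hopkins dual of $\pi_{2p-2}(E_h)/p$ has, up to a shift, the cohomology of $\GL_h(\Z_p)$ with coefficients in $\Sym^{p-1-h}\otimes\det$.
\item The equivariant, compactly supported mod $p$ prismatic cohomology of Lubin--Tate space, with suitable coefficients, is a successive extension of Breuil--Kisin twists.
\item The corresponding \'etale cohomology of Drinfeld space is finite, and its Galois constituents are powers of the cyclotomic character.
\end{enumerate}
\textbf{II$\implies$I}:\quad We twist the sphere by the $J$-homomorphism, as was done at small primes in \cite{BGHS,BBGHPS}.

\noindent\textbf{III$\implies$II}:\quad This is a Lie algebra computation that extends \cite{DLH}. The answer has the $K(1)$-local shape predicted by chromatic splitting (compare \cite{OAI2}), although we do not invert $v_1$.

\noindent\textbf{IV$\implies$III}:\quad The groups in III form one Hodge--Tate weight space. With constant coefficients, IV also shows that the Cartier operator is bijective, and this gives Theorem B.

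\noindent\textbf{V$\implies$IV}:\quad The idea of combining the two towers with integral $p$-adic Hodge theory is due to \cite{BSSW}; see \cite{BMR} for a characteristic $p$ variant. We add that the loss in this comparison has $p$-adic valuation less than $1$ when the Hodge--Tate weights lie in $[0,p-2]$. For proper varieties this principle goes back to Fontaine--Laffaille theory; see \cite{Min} for the prismatic form.

The proof of Theorem C is independent and elementary. It uses the Tate cohomology of the involution given by $\sqrt{-1}$ in the quotient of the stabilizer group by $\{\pm1\}$.

\subsection{Notations and Conventions}
We assume $h\ge2$, and all group cohomology is continuous. Put $\W=W(\F_{p^h})$, $R=\pi_0(E_h)$, $\omega=\pi_2(E_h)$ and $A=R/p$, and let $\m$ be the maximal ideal of $A$. The universal $p$-divisible group over $R$ is $\cG$, and $\Omega^j$ denotes continuous differential forms. We write $G=\cO_D^\times$ for the small stabilizer group, where $D$ is the division algebra of invariant $1/h$, and
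\[K=\GL_h(\Z_p),\qquad L=\Z_p^\times\times\GL_d(\Z_p)\subset K.\]
Omitted coefficients are $\F_p$. For a Morava module $M$, Galois descent gives $H^*(G;M)=H^*(\G_h;M)\otimes\W$, and likewise in homology.

Put $k=\overline\F_p$ and $W=W(k)$. Let $C$ be a completed algebraic closure of $W[1/p]$, with Galois group $\Gamma$ and tilted ring of integers $\cO^\flat$. From \S\ref{sub:towers} to the end of \S\ref{sec:prism}, we extend scalars in $R$, $A$, $\omega$ and $\cG$ from $\W$ to $W$.

\section{The $K(h)$-local Picard group}
\subsection{Definitions}
Let $(p-1)\nmid h$. The differential $d_{2p-1}$ on the unit class of an exotic spectrum defines a homomorphism
\[\ev_2\colon\kappa_h\to H^{2p-1}(\G_h;\pi_{2p-2}(E_h)).\]
The groups $H^s(\G_h;\pi_t(E_h))$ vanish unless $s\le h^2$ and $(2p-2)\mid t$. This gives:

\begin{prop}[{\cite[\S1.2]{CZ}}]\label{prop:inj}
If $h^2<4p-3$, then $\ev_2$ is injective.
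\end{prop}

By \cite{Mor}, the $K(h)$-local Picard spectrum is the connective spectrum of global sections of a hypercomplete sheaf $\mathfrak{pic}$ on the pro-\'etale site of $B\G_h$. Its homotopy sheaves in degrees $t\ge2$ are $\pi_{t-1}(E_h)$. Put $\mathcal P=\tau_{\ge2}\mathfrak{pic}$. By sparseness,
\begin{equation}\label{eq:trunc}
R\Gamma(\tau_{\le2p-1}\mathcal P)\simeq\Sigma^{2p-1}R\Gamma(\G_h;\pi_{2p-2}(E_h)).
\end{equation}
The group $\pi_0R\Gamma(\mathcal P)$ maps onto $\kappa_h$, and the composite with $\ev_2$ is the projection to $\pi_0$ of \eqref{eq:trunc}; see \cite[\S1.3]{CZ}.

\subsection{Exotic elements from the $J$-homomorphism}
Let $\alpha_1\in H^1(\G_h;\pi_{2p-2}(E_h))$ be the Bockstein of $v_1$. It is represented by $t_1$, so it is nonzero even modulo the maximal ideal of $R$. It detects the homotopy class of the same name.

\begin{prop}\label{prop:J}
Suppose that $p>h+1$ and that $H^*(\G_h;\Z_p)$ is torsion free. Then the image of $\ev_2$ contains $\alpha_1\cdot H^{2p-2}(\G_h;\Z_p)$.
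\end{prop}
\begin{proof}
The $J$-homomorphism $ku\to\mathfrak{pic}(S^0)$ and the unit map send the constant sheaf $\tau_{\ge2p-2}ku$ to $\mathcal P$. Since $\mathcal P$ is Postnikov complete and $p$-complete, this map extends to the corresponding completion $\mathcal K$ of the constant sheaf.

The descent spectral sequence of $\mathcal K$ has a torsion free $E_2$-page with a horizontal vanishing line. Its differentials have finite order, because the $k$-invariants of $ku$ do. So it degenerates, and every $x\in H^{2p-2}(\G_h;\Z_p)$ lifts to $\pi_0R\Gamma(\mathcal K)$.

The map $\mathcal K\to\tau_{\le2p-1}\mathcal P$ factors through $\tau_{\le2p-1}\mathcal K=\Sigma^{2p-2}\Z_p$. By adjunction, it corresponds to a map from $\Sigma^{2p-2}H\Z$ to \eqref{eq:trunc}. The target is $(2p-2)$-truncated, as $H^0(\G_h;\pi_{2p-2}(E_h))=0$. Hence the map is determined by its effect on $\pi_{2p-2}$, and it is multiplication by the resulting class in $H^1(\G_h;\pi_{2p-2}(E_h))$. This class is a unit multiple of $\alpha_1$, because $J$ maps $\pi_{2p-2}ku$ onto $\pi_{2p-3}S^0_{(p)}$. So $\ev_2$ takes the lift of $x$ to a unit multiple of $\alpha_1x$.
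\end{proof}

\section{Duality}
\subsection{Poincar\'e duality}
We write $M^\vee$ for the continuous linear dual of $M$ over the residue field. The orientation character of $G$ is trivial \cite{BGHS}.

\begin{lem}\label{lem:forms}
For fixed $h$ and $p$, the integral, mod $p$, homological and cohomological forms of the conjecture are all equivalent to $H^*(G;\m)=0$, and to $H^*(G;\m^\vee)=0$.
\end{lem}
\begin{proof}
The module $R/\W$ is $p$-torsion free with reduction $A/\F_{p^h}\cong\m$, and its homology and cohomology groups are pro-$p$. By Nakayama's lemma, each integral form is equivalent to its mod $p$ form. As $H^*(G;\m^\vee)$ is dual to $H_*(G;\m)$, it remains to compare $H_*(G;\m)$ with $H^*(G;\m)$.

Take a uniform open normal subgroup $G_0$. Put $Q=G/G_0$ and $X=R\Gamma(G_0;\m)$, a bounded complex of $\F_p[Q]$-modules. Then $X^{hQ}$ computes $H^*(G;\m)$. By Poincar\'e duality, $X_{hQ}$ computes $H_*(G;\m)$ up to a shift.

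Let $Y$ be the tensor product of the cones of a homogeneous system of parameters of $H^*(Q)$. It has trivial support variety, so it is perfect, and $(X\otimes Y)_{hQ}\simeq(X\otimes Y)^{hQ}$. These are the Koszul complexes of $X_{hQ}$ and $X^{hQ}$ on operators of nonzero degree. A complex that is bounded on one side vanishes if and only if such a Koszul complex does.
\end{proof}

\subsection{Gross--Hopkins duality}
Let $\omega'$ be the module of invariant differentials of $\cG^\vee$, which has rank $d$. The Kodaira--Spencer isomorphism $\Omega^1\cong\omega\otimes\omega'$ and the residue pairing give equivariant isomorphisms
\begin{equation}\label{eq:GH}
\Omega^d\cong\omega^d\otimes\det\omega',\qquad (\omega^j/p)^\vee\cong H^d_\m(\Omega^d\otimes\omega^{-j}/p).
\end{equation}
Moreover, $\Omega^d$ is a determinant twist of $\omega^h$ \cite{GH}. For $j=0$, the Cartier operator $\mathcal C$ on $H^d_\m(\Omega^d/p)$ is the transpose of the Frobenius of $A$. So it preserves the decomposition $A^\vee=k\oplus\m^\vee$ and is locally nilpotent on $\m^\vee$.

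\subsection{The two towers}\label{sub:towers}
Let $\LT$ be the rigid generic fiber of $\mathrm{Spf}\,R$, and let $\mathcal H\subset\PP^d$ be the complement of the $\Q_p$-rational hyperplanes. By the theorem of Faltings, Fargues and Scholze--Weinstein \cite{SW,BSSW}, the $K$-torsor of bases of $T_p\cG$ over $\LT$ is equivariantly isomorphic to a pro-\'etale $G$-torsor over $\mathcal H$. Thus, compatibly with $\Gamma$,
\[\mathcal Y:=[\LT_C/G]\cong[\mathcal H_C/K].\]

Define $R\Gamma_c(\mathcal Y;-)$ by totalizing, over the nerve $G^a\times\LT_C$, the colimit of cohomology with supports in closed quasi-compact subsets. The nerve $K^a\times\mathcal H_C$ gives the same result. Indeed, both torsors are quasi-compact, so the systems of supports are cofinal in each other, and filtered colimits commute with totalizations of coconnective complexes.

\begin{prop}\label{prop:drinfeld}
Let $\tau$ be a finite continuous $\F_p[K]$-module, viewed as a local system on $\mathcal Y$.
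\begin{enumerate}
\item The groups $H^n_c(\mathcal Y;\tau)$ are finite, and their $\Gamma$-constituents have the form $\F_p(-j)$. The map
\[R\Gamma_c(\mathcal Y;\tau)\otimes\cO_C/p\to R\Gamma_c(\mathcal Y;\tau\otimes\cO^+/p)\]
is an almost isomorphism.
\item If $p>h$, there is a natural surjection $H^n_c(\mathcal Y;\tau)\to H^{n-2d}(K;\tau)(-d)$ whose kernel has no constituent $\F_p(-d)$.
\item If $p>h$, then $H^*(G)$ acts on this quotient through a ring map $\rho\colon H^*(G)\to H^*(K)$ that does not depend on $\tau$.
\end{enumerate}
\end{prop}
\begin{proof}
We use Orlik's resolution \cite{Orl}; compare \cite{CDHN}. For $\emptyset\ne J\subset\{1,\dots,d\}$, let $f_J\colon Y_J\to\PP^d_C$ be the space of pairs consisting of a flag in $\Q_p^h$ with dimensions $J$ and a point on the projectivization of its smallest member. Let $j\colon\mathcal H_C\to\PP^d_C$ be the inclusion. For $\cF=\F_p$ or $\cO^+/p$, the complex
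\[0\to j_!j^*\cF\to\cF\to\bigoplus_{|J|=1}f_{J*}f_J^*\cF\to\bigoplus_{|J|=2}f_{J*}f_J^*\cF\to\cdots\]
is exact. Indeed, at a point outside $\mathcal H_C$, its stalk is the complex of locally constant cochains on the poset of proper rational subspaces containing that point. This poset has a least element.

Now $[Y_J/K]=[\PP_C^{i-1}/P_J]$, where $i=\min J\le d$ and $P_J\subset K$ is the stabilizer of a flag. Statement (1) holds for these stacks and for $[\PP^d_C/K]$. This follows from the finiteness of the cohomology of compact $p$-adic Lie groups and from the primitive comparison theorem for projective spaces \cite[Theorem 5.1]{Sch}. So (1) holds for $\mathcal Y$.

In these groups, the contribution of $H^{2d}(\PP^d_C)$ is $H^{*-2d}(K;\tau)(-d)$. Every other contribution has constituents $\F_p(-j)$ with $0\le j<d$. These differ from $\F_p(-d)$ when $d\le p-2$, which proves (2).

Multiplication by $x\in H^*(G)$ commutes with $\Gamma$. It therefore descends to an operation on $H^*(K;\tau)$ that is natural in $\tau$ and commutes with connecting maps up to sign. Every class is obtained from $1\in H^0(K)$ by maps of coefficients and connecting maps. So the operation is multiplication by $\rho(x):=x\cdot1$.
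\end{proof}

\section{Prismatic cohomology of Lubin--Tate space}\label{sec:prism}
\subsection{Two crystals}
Write $\cO$ for the prismatic structure sheaf, $I$ for its Hodge--Tate ideal, and $\{j\}$ for Breuil--Kisin twists. An $F$-crystal has \emph{height $\le r$} if its Frobenius is integral with cokernel killed by $I^r$.

Let $\cM$ be the contravariant prismatic Dieudonn\'e crystal of $\cG^\vee$ \cite{ALB}. It is a vector bundle of rank $h$ and height $\le1$, with \'etale realization $T_p\cG(-1)$ \cite{DLMS}. There is a natural exact sequence
\begin{equation}\label{eq:HT}
0\to\omega^{-1}\otimes\cO/I\to\cM/I\to\omega'\otimes\cO/I\{-1\}\to0,
\end{equation}
whose left term is generated by the image of Frobenius. In particular, the Frobenius of $(\det\cM)\{d\}$ is an isomorphism. We treat two cases together:
\begin{enumerate}[label=(\alph*)]
\item $p\ge h$, $m=0$ and $\cE=\cO/p$;
\item $p>h+1$, $m=p-1-h$ and $\cE=\Sym^m\cM\otimes(\det\cM)\{d\}/p$.
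\end{enumerate}
In both cases $\cE$ has height $\le m$. Put $r=m+d$. Then $r\le p-2$, except that $r=p-1$ when $p=h$. The \'etale realization $\LL$ of $\cE$ is $\F_p$ in case (a). In case (b) it is $V(-m-1)=V(d)$, where
\[V=\Sym^m(\F_p^h)\otimes\det.\]

The continuous functions $G^a\to R$ form a cosimplicial ring $R^a$, over which $\cG$ is defined. The ring $R^a/p$ is a power series ring in $u_1,\dots,u_d$ over a perfect ring. So $R^a$ is quasi-syntomic, and its $p$-completed cotangent complex is $R^a\otimes_R\Omega^1$. From now on we give $R^a$ the $p$-adic topology, and we let $Z\subset\mathrm{Spf}\,R^a$ be the closed set cut out by $\m$. For a prism $(\mathfrak A,I)$ over $W$ with $\mathfrak A/I$ $p$-torsion free, set
\[N(\mathfrak A)=\mathrm{Tot}_a\,R\Gamma_Z\bigl(((R^a\widehat\otimes_W\mathfrak A/I)/\mathfrak A)_\Prism;\cE\bigr).\]
Let $N$ be its value on the Breuil--Kisin prism $\mathfrak S=(W[[z]],(z-p))$. This is a derived $z$-complete complex of $k[[z]]$-modules with a Frobenius $\varphi$. Write
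\[M^n=H^n(N),\qquad\Hb^n=H^n(N/z),\qquad H^n_\et=H^n_c(\mathcal Y;\LL).\]

Modulo $(p,I)$, crystals on $W$ are representations of the commutative group $\G_m^\sharp\supset\mu_p$ \cite[\S\S3.4--3.5]{BL}. They thus decompose functorially into weights $j\in\Z/p$. We normalize the weights so that $\cO\{-j\}$ has weight $j$.

\begin{lem}\label{lem:weights}
The complex $N(\mathfrak A)$ commutes with completed base change. The weight spaces of $\Hb^n$ satisfy
\[\Hb^n_d=H^{n-2d}(G;A^\vee)\ \text{ in case (a)},\qquad\Hb^n_0=H^{n-d}(G;(\omega^{p-1}/p)^\vee)\ \text{ in case (b)}.\]
\end{lem}
\begin{proof}
By \eqref{eq:HT}, $\cE/I$ is filtered by twists $\mathcal V_i\{-i\}$, $0\le i\le m$, of equivariant vector bundles on $A$. The Hodge--Tate comparison \cite{BS} then gives a finite natural filtration of $N(\mathfrak A)/I$ with graded pieces
\[R\Gamma\bigl(G;H^d_\m(\mathcal V_i\otimes\Omega^l)\bigr)[-d-l]\otimes_k\mathfrak A/(p,I)\{-i-l\},\qquad0\le l\le d.\]
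These commute with base change, and their weights $i+l$ lie in $[0,r]\subset[0,p-1]$. In case (a), only $l=d$ has weight $d$. In case (b), only $i=l=0$ has weight $0$, and
\[\mathcal V_0=\omega^{-m-1}\otimes\det\omega'/p=\Omega^d\otimes\omega^{1-p}/p.\]
Now apply \eqref{eq:GH}.
\end{proof}

The next lemma is known for smooth formal schemes \cite{BS,GL}. We give the argument for the rings $R^a$.

\begin{lem}\label{lem:height}
There is a map $\psi\colon N\to\varphi^*N$ with $\varphi\psi=z^r$ and $\psi\varphi=z^r$. In case (a), the induced semilinear endomorphism $\bar\psi$ of $\Hb^n$ kills the weights $<d$ and induces $\pm\mathcal C$ on the quotient $\Hb^n_d$.
\end{lem}
\begin{proof}
Work on the quasi-syntomic site of $R^a$, relative to $\mathfrak S$. The Frobenius twist $\Prism^{(1)}$ of prismatic cohomology has a Nygaard filtration $\mathcal N^i$ with
\[\varphi\colon\mathcal N^i/\mathcal N^{i+1}\cong\mathrm{Fil}^{\rm conj}_i\overline\Prism\{i\},\qquad\mathcal N^{i+1}/I\mathcal N^i\cong\mathrm{Fil}^{i+1}_{\rm Hodge}\mathrm{dR};\]
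see \cite[\S15]{BS} and \cite[\S\S5.1--5.2]{BL}. Put $\mathsf F^i=R\Gamma(\cE^{(1)}\otimes\mathcal N^i)$, so that $\mathsf F^0=\varphi^*R\Gamma(\cE)$. We claim that Frobenius is an isomorphism
\begin{equation}\label{eq:nyg}
\mathsf F^d\to z^dR\Gamma(\varphi^*\cE).
\end{equation}

First, $\mathsf F^{d+1}/z\mathsf F^d=0$. Indeed, $\cE^{(1)}/z$ is a twist of $\cE/I$, so it is filtered by pullbacks of vector bundles on $R^a/p$. The projection formula reduces the assertion to the vanishing of $\mathrm{Fil}^{d+1}_{\rm Hodge}$ on the derived de Rham complex of $R^a/p$. This holds because that ring has a $p$-basis with $d$ elements.

Modulo $z$, the map \eqref{eq:nyg} is therefore the map $\mathrm{Fil}^{\rm conj}_d\overline\Prism\to\overline\Prism$ tensored with the vector bundle $\cE^{(1)}/\mathcal N^1$ on $R^a/p$. This is an isomorphism, and the claim follows by completeness.

Define $\psi$ by composing $z^m\varphi_\cE^{-1}$, multiplication by $z^d$, the inverse of \eqref{eq:nyg}, and $\mathsf F^d\to\mathsf F^0$. All these maps are natural, so we may take supports and totalize. In case (a), the reduction of $\psi$ is the projection $\overline\Prism/p\to\Omega^d[-d]/p$ followed by the inclusion into the de Rham complex. The de Rham comparison identifies the Hodge--Tate isomorphism with the Cartier isomorphism, which gives the last assertion.
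\end{proof}

\subsection{Comparison with \'etale cohomology}
Map $\mathfrak S$ to $A_{\inf}$ by $z\mapsto[p^\flat]$. Then $N(A_{\inf})=N\widehat\otimes\cO^\flat$ and $\cO^\flat/z=\cO_C/p$. Put $N_\infty=R\lim_nR\Gamma_c(\mathcal Y;\LL\otimes\cO^{\flat+}/z^n)$.

\begin{lem}\label{lem:etale}
There are maps
\[N\widehat\otimes\cO^\flat\longrightarrow N_\infty\longleftarrow R\Gamma_c(\mathcal Y;\LL)\otimes\cO^\flat\]
compatible with $\varphi$, $\Gamma$ and $H^*(G)$. The second is an almost isomorphism. For all $n$ and all $c>r/(p-1)$, the first induces maps on cohomology modulo $z^n$ whose kernels and cokernels are killed by $z^c$.
\end{lem}
\begin{proof}
The assertion on the second map follows from Proposition \ref{prop:drinfeld}(1) by d\'evissage. For the first, consider the Frobenius system
\[N(A_{\inf})\to(\varphi^{-1})^*N(A_{\inf})\to(\varphi^{-2})^*N(A_{\inf})\to\cdots.\]
By Lemma \ref{lem:height}, the $s$-th arrow has an inverse up to $z^{r/p^s}$. Since $\sum_{s\ge1}r/p^s=r/(p-1)$, it suffices to give a natural almost isomorphism from the colimit modulo $z^n$ to $N_\infty/z^n$.

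We first ignore supports. Let $\mathrm{Spf}\,S$ be an affine open of $\mathrm{Spf}(R^a\widehat\otimes\cO_C)$. Evaluating $\cE$ on perfectoid spaces gives a map to the $v$-cohomology of $\cE(\cO^{\flat+})$ on the generic fiber. A Frobenius matrix of $\cE$ is integral, and so is $z^m$ times its inverse. Taking norms in the equation $\varphi(X)=X\cdot(\text{Frobenius matrix})$ for a comparison matrix $X$ gives
\[z^{m/(p-1)}\,\LL\otimes\cO^{\flat+}\subset\cE(\cO^{\flat+})\subset\LL\otimes\cO^{\flat+}.\]
Hence the Frobenius colimit of $\cE(\cO^{\flat+})$ is almost $\LL\otimes\cO^{\flat+}$.

Compute prismatic cohomology with the \v Cech nerve $S^\bullet$ of the perfectoid cover obtained by adjoining the $p$-power roots of the $u_i$. The completed Frobenius colimit of $\Prism_{S^b}/p$ is the tilt of the perfectoidization of $S^b$ \cite[\S7]{BS}. The generic fibers of these perfectoidizations form the \v Cech nerve of an affinoid perfectoid $v$-cover, on whose terms $\cE(\cO^{\flat+})$ is almost acyclic. So the colimit modulo $z^n$ is almost the cohomology of $\LL\otimes\cO^{\flat+}/z^n$ on the generic fiber of $\mathrm{Spf}\,S$.

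Finally we compare supports. In the generic fiber of the $p$-adic formal scheme $\mathrm{Spf}(R^a\widehat\otimes\cO_C)$, the open locus where all $u_i$ are topologically nilpotent is $G^a\times\LT_C$. Its complement is $\bigcap_s\bigcup_i\{|u_i|^s\ge|p|\}$. This has the same rank one points as $\bigcup_i\{|u_i|=1\}$, which is the generic fiber of the complement of $Z$. The two therefore have almost the same cohomology with coefficients in $\LL\otimes\cO^{\flat+}/z^n$. Thus supports in $Z$ become compact supports on $G^a\times\LT_C$. Now totalize over $a$.
\end{proof}

We use that \'etale realization is an equivalence from mod $p$ $F$-crystals on $W$ with $I$ inverted to $\F_p$-representations of $\Gamma$ \cite[\S3]{BS2}. In the next lemma, $\cO\{-j\}$ denotes the mod $p$ twist.

\begin{lem}\label{lem:crystal}
Let $M$ be a locally free mod $p$ $F$-crystal on $W$ of height $\le r$. Suppose that all constituents of its \'etale realization $M_\et$ are powers of $\F_p(1)$.
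\begin{enumerate}
\item $M$ is a successive extension of twists $\cO\{-j\}$ with $0\le j\le r$.
\item Let $r\le p-2$ and $0\le j\le p-2$. Let $M_\et\to Q(-j)$ be a surjection, where $\Gamma$ acts trivially on $Q$ and the kernel has no constituent $\F_p(-j)$. Then $(M/I)_j\cong Q\otimes k\{-j\}$, naturally.
\end{enumerate}
\end{lem}
\begin{proof}
A surjection $M_\et\to\F_p(-j)$ gives a map $M\to\cO\{-j\}[1/I]$. Evaluating on $\mathfrak S$, we see that its image is $I^t\cO\{-j\}$ for some $t$ and that its kernel is locally free. Modulo $p$ we have $\varphi^*\cO\{1\}=\cO\{p\}$, so $I\cong\cO\{1-p\}$. The image is therefore $\cO\{-j'\}$ with $j'=j+t(p-1)$. Both $\varphi$ and $z^r\varphi^{-1}$ pass to the kernel and the image, so these have height $\le r$. In particular $0\le j'\le r$, and (1) follows by induction.

Under the hypotheses of (2), we must have $t=0$. Applying this along a flag in $Q$ gives a natural surjection $M\to Q\otimes\cO\{-j\}$. Its kernel is built from twists $\cO\{-j''\}$ with $j''\ne j$ and $0\le j''\le p-2$, which do not have weight $j$.
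\end{proof}

\begin{prop}\label{prop:comparison}
Let $p>h$. Then $M^n$ is a locally free $F$-crystal of finite rank and height $\le r$, with \'etale realization $H^n_\et$, and $\Hb^n=M^n/z$. There are isomorphisms of $H^*(G)$-modules
\begin{align*}
H^*(G;A^\vee)&\cong H^*(K)\otimes k,\\
H^*(G;(\omega^{p-1}/p)^\vee)&\cong H^{*-d}(K;V)\otimes k\qquad\text{if }p>h+1,
\end{align*}
where $H^*(G)$ acts on the right through $\rho$.
\end{prop}
\begin{proof}
Since $r<p-1$, Lemma \ref{lem:etale} gives a linear map
\[\Hb^n\otimes_k\cO^\flat/z\to H^n_\et\otimes\cO^\flat/z\]
whose kernel is killed by $z^c$ for some $c<1$. A finitely generated submodule of the target needs at most $\dim H^n_\et$ generators, because $\cO^\flat$ is a valuation ring. Hence $\dim\Hb^n\le\dim H^n_\et$. As $M^n/z\subset\Hb^n$ and $M^n$ is derived complete, $M^n$ is finitely generated.

Passing to the limit in Lemma \ref{lem:etale} and inverting $z$ gives $M^n\otimes C^\flat\cong H^n_\et\otimes C^\flat$, compatibly with $\varphi$ and $\Gamma$. Therefore
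\[\dim H^n_\et=\operatorname{rank}M^n\le\dim M^n/z\le\dim\Hb^n\le\dim H^n_\et.\]
So $M^n$ is free and $\Hb^n=M^n/z$. By Lemma \ref{lem:weights}, $M^n$ inherits a descent datum along the cover $\mathfrak S$, and by Lemma \ref{lem:height} it has height $\le r$.

Now apply Lemma \ref{lem:crystal}(2) to the surjection of Proposition \ref{prop:drinfeld}(2). In case (a), the quotient is $H^{n-2d}(K)(-d)$ and $j=d$. In case (b), we have $\LL=V(d)$, so the quotient is $H^{n-2d}(K;V)$ and $j=0$. Lemma \ref{lem:weights} identifies the two weight spaces.
\end{proof}

\subsection{The Chromatic Vanishing Conjecture}
The \emph{stable rank} of a semilinear endomorphism of a finite-dimensional $k$-vector space is the dimension of the intersection of the images of its powers. It is additive in exact sequences.

\begin{thm}[Main Theorem B]\label{thm:B}
If $p>h$, the Chromatic Vanishing Conjecture holds, and $\rho\colon H^*(G)\to H^*(K)$ is an isomorphism.
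\end{thm}
\begin{proof}
Work in case (a). By Proposition \ref{prop:comparison} and Lemma \ref{lem:crystal}, $M^n$ is built from twists $\cO\{-j\}$ with $0\le j\le d$. On such a piece, $\psi=z^d\varphi^{-1}$ is a unit times $z^{d-j}$. So the stable rank of $\bar\psi$ is the number of pieces with $j=d$, which is $\dim\Hb^n_d$. By Lemma \ref{lem:height}, $\mathcal C$ is bijective on $\Hb^n_d=H^{n-2d}(G;A^\vee)$. It is locally nilpotent on the summand $H^{n-2d}(G;\m^\vee)$, so that summand is zero. Lemma \ref{lem:forms} gives the conjecture.

Proposition \ref{prop:comparison} now says that $H^*(K)\otimes k$ is free over $H^*(G)\otimes k$ on a class of degree $0$. So $\rho$ is bijective.
\end{proof}

For $p=h=2$ the conjecture is known \cite{BGH}. The coefficient theorem of \cite{OAI1} states that $H^s(G;\pi_t(E_h)/p)$ is finite for all $s$, $t$, $h$ and $p$. It supplies the hypothesis of the next result.

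\begin{prop}\label{prop:border}
Let $p=h$ be odd. If the groups $H^s(G;\pi_0(E_h)/p)$ are finite, then the conjecture holds.
\end{prop}
\begin{proof}
Work in case (a), with $r=d=p-1$. Since $(p-1)\nmid h$, Poincar\'e duality shows that $\Hb^n_d$ is finite dimensional.

The module $\cO^\flat$ is topologically free over $k[[z]]$. So Lemma \ref{lem:etale} shows that the torsion submodule $T^n\subset M^n$ is bounded, and that $M^n/T^n$ is free of finite rank with \'etale realization $H^n_\et$. If $T^n$ has exponent $z^t$, then $\varphi^*T^n$ has exponent $z^{pt}$. The identity $\psi\varphi=z^{p-1}$ gives $pt\le t+p-1$, so $zT^n=0$. The same identity shows that $\varphi$ is injective on $T^n$, with a left inverse induced by $\psi$.

The space $\Hb^n$ has a filtration, compatible with weights and with $\bar\psi$, whose graded pieces are
\[T^n,\qquad(M^n/T^n)/z,\qquad T^{n+1}\{1\}.\]
On the last piece, $\bar\psi$ is the left inverse just found. The Frobenius of $\overline\Prism/p$ factors through its weight $0$ piece, so $\varphi(T^n)\subset T^n_0$. As $-1\equiv d$ modulo $p$, the space $T^n_0\{1\}$ is a quotient of $\Hb^{n-1}_d$ and is finite dimensional. Since $\varphi$ is injective, $T^n=T^n_0$ for all $n$.

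Thus the first piece has no weight $d$ part, while the last piece has weight $d$ and $\bar\psi$ is bijective on it. Lemma \ref{lem:crystal}(1) applies to $M^n/T^n$. So the stable rank of $\bar\psi$ is at least $\dim\Hb^n_d$, and we finish as in Theorem \ref{thm:B}.
\end{proof}

\section{Cohomology of the general linear group}
In this section $p>h+1$.

\subsection{Lazard's spectral sequence}
Let $\Iw\subset K$ be the upper triangular Iwahori subgroup and $T$ the diagonal torus over $\F_p$. The pro-$p$ Iwahori subgroup has a $p$-valuation in which the matrix unit $E_{ab}$ has degree $(b-a)/h$ and $p$ has degree $1$. Its mod $p$ graded Lie algebra is $\mathfrak g=\mathfrak n\ltimes(\mathfrak{gl}_h/\mathfrak n)$, where $\mathfrak n$ is the strictly upper triangular subalgebra \cite{DLH}. It has a basis $e_{ab}$, given by $E_{ab}$ for $a<b$ and by $pE_{ab}$ for $a\ge b$. For finite filtered modules $\tau$, there is a spectral sequence \cite{Laz,Sor}
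\begin{equation}\label{eq:laz}
H^*(\mathfrak g;\mathrm{gr}\,\tau)^T\Longrightarrow H^*(\Iw;\tau).
\end{equation}
It is natural in $\tau$ and under restriction to closed subgroups.

\begin{thm}[Dotto--Le Hung \cite{DLH}]\label{thm:DLH}
We have $H^*(K)\cong H^*(\Iw)\cong\Lambda(x_1,x_3,\dots,x_{2h-1})$ with $|x_i|=i$. More precisely, \eqref{eq:laz} degenerates for $\tau=\F_p$, and $H^*(\mathfrak g)^T$ is the homology of the Koszul complex
\[\F_p[\xi_1,\dots,\xi_h]/(c_1,\dots,c_h)\otimes\Lambda(e_{11}^*,\dots,e_{hh}^*).\]
Here $\xi_a$ is the coboundary of $e_{aa}^*$, and the $c_i$ are the elementary symmetric polynomials in the $\xi_a$.
\end{thm}

\begin{cor}\label{cor:res}
The restriction $H^*(K)\to H^*(\GL_d(\Z_p))$ is surjective.
\end{cor}
\begin{proof}
The Koszul complex is the Hochschild--Serre $E_2$-page for the central subalgebra spanned by the $e_{aa}$. Its homology is $\mathrm{Tor}^{\F_p[c_1,\dots,c_h]}(\F_p,\F_p)$. Restriction kills $\xi_h$ and $e_{hh}^*$ and preserves the other generators. So it sends $c_h$ to $0$ and $c_i$ to $c_i$ for $i<h$, and it is onto on Tor. All the spectral sequences degenerate and have finite filtrations.
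\end{proof}

\begin{prop}\label{prop:V}
There is an isomorphism of $H^*(K)$-modules $H^*(K;V)\cong H^{*-d}(L)$.
\end{prop}
\begin{proof}
View $V$ as the polynomials of degree $m\ge1$ in $y_1,\dots,y_h$, twisted by $\det$. Let $P_i\subset K$ be the stabilizer of the hyperplane spanned by the $y_l$ with $l\ne i$. The coefficient of $y_i^m$ is a $P_i$-equivariant map from $V$ to the character $\delta_i(g)=g_{ii}^{-h}\det g$.

This character is the top exterior power of the mod $p$ Lie algebra $\mathfrak u$ of the unipotent radical of $P_i$. The central $\F_p^\times$ in the $i$-th diagonal entry acts on $\Lambda^j\mathfrak u^*\otimes\delta_i$ with weight $j-d$. As $d<p-1$, the Hochschild--Serre spectral sequence gives $H^*(P_1;\delta_1)=H^{*-d}(L)$. Similarly, $H^*(P_1)=H^*(L)$.

It remains to show that $V\to\mathrm{Ind}_{P_1}^K\delta_1$ is an isomorphism on the cohomology of $K$. The index of $\Iw$ is prime to $p$, so we may check this on $\Iw$. Give $y_a$ degree $-a/h$. Then $\mathrm{gr}\,V$ is $V$ with its usual $\mathfrak n$-action, and $\mathfrak{gl}_h/\mathfrak n$ acts by zero. By Mackey's formula and \eqref{eq:laz}, it suffices to prove that
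\begin{equation}\label{eq:lie}
H^*(\mathfrak g;V)^T\to\bigoplus_iH^*(\mathfrak p_i;\delta_i)^T
\end{equation}
is bijective. Here $\mathfrak p_i$ is spanned by all $e_{ab}$ except the $e_{il}$ with $l\ne i$.

Filter both sides by the height of the weight in $\Lambda(\mathfrak{gl}_h/\mathfrak n)^*$. The first page on the left is
\[\bigl(H^*(\mathfrak n;V)\otimes\Lambda(e_{ba}^*:a<b)\bigr)^T\otimes\Lambda(e_{11}^*,\dots,e_{hh}^*).\]
Put $\varrho=(d,\dots,1,0)$. The highest weight of $V$ plus $\varrho$ is $(p-1,d,\dots,1)$. This lies in the lowest alcove, so Kostant's theorem holds modulo $p$ \cite{PT}. It gives a basis of $H^*(\mathfrak n;V)$ indexed by the rearrangements $\mu$ of $(p-1,d,\dots,1)$. If $\mu_i=p-1$, the basis element has weight $\mu-\varrho$ and is
\[\bigwedge_{a<b,\ \mu_a<\mu_b}e_{ab}^*\otimes y_i^m.\]

A monomial in the $e_{ba}^*$ determines a tournament on $\{1,\dots,h\}$, in which $b$ beats $a<b$ exactly when $e_{ba}^*$ occurs. The monomial has weight $\varrho-s$, where $s\in[0,d]^h$ is the vector of scores. So $T$-invariance means $s\equiv\mu$ modulo $p-1$. This forces $s_i=0$ and $s_l=\mu_l$ for $l\ne i$. The scores are then distinct, so the tournament is the unique transitive one with these scores. Over $\Lambda(e_{11}^*,\dots,e_{hh}^*)$, the first page therefore has the basis
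\begin{equation}\label{eq:basis}
\bigwedge_{l\ne i}e_{li}^*\ \wedge\bigwedge_{\substack{a<b,\ \mu_a<\mu_b\\ a,b\ne i}}e_{ab}^*e_{ba}^*\ \otimes y_i^m.
\end{equation}

In the $i$-th summand on the right of \eqref{eq:lie}, invariance under the $i$-th diagonal entry forces all $d$ factors $e_{li}^*$ to occur. What remains is the complex of the Levi subgroup with trivial coefficients. The same argument for $\GL_d$ shows that its first page has as a basis the images of the elements \eqref{eq:basis} with $\mu_i=p-1$. These elements map to zero in the other summands. So \eqref{eq:lie} is bijective.
\end{proof}

\subsection{Consequences for exotic Picard groups}
\begin{thm}\label{thm:alpha}
The groups $H^*(\G_h;\Z_p)$ are torsion free, and
\[H^*(\G_h;\pi_{2p-2}(E_h))=\alpha_1\cdot H^*(\G_h;\Z_p).\]
This is an $\F_p$-vector space with Poincar\'e series $t\prod_{i=1}^{d}(1+t^{2i-1})$.
\end{thm}
\begin{proof}
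By Theorems \ref{thm:B} and \ref{thm:DLH}, $H^*(G)$ has total dimension $2^h$. So does $H^*(G;\Q_p)$ \cite{Laz}, and hence $H^*(G;\Z_p)$ is torsion free. Conjugation by $D^\times$ is trivial on rational cohomology and $p\nmid h$, so $H^*(\G_h;\Z_p)=H^*(G;\Z_p)$.

Combine Propositions \ref{prop:comparison} and \ref{prop:V} with Poincar\'e duality for $G$ and $L$. Their dimensions are $h^2$ and $d^2+1=h^2-2d$. After extending scalars to $k$, we obtain
\[H^*(G;\omega^{p-1}/p)\cong H^*(L)\]
as modules over $H^*(G)\cong H^*(K)$. By Corollary \ref{cor:res}, this module is generated by its degree $0$ part together with any degree $1$ class outside $H^1(G)\cdot H^0$. We may take as generators $v_1$ and the reduction of $\alpha_1$. Indeed, multiples of $v_1$ vanish modulo $\m$, and $\alpha_1$ does not.

The central element $1+p$ shows that $p$ kills $H^*(G;\omega^{p-1})$. So the Bockstein maps $H^s(G;\omega^{p-1}/p)$ onto $H^{s+1}(G;\omega^{p-1})$. It is linear over $H^*(G;\Z_p)$, sends $v_1$ to $\alpha_1$, and kills the other generator. This proves the first formula.

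If $f(t)$ is the Poincar\'e series of $H^*(G;\omega^{p-1})$, then $(1+t^{-1})f(t)$ is that of $H^*(L)$. The latter is $(1+t)\prod_{i=1}^d(1+t^{2i-1})$.
\end{proof}

\begin{thm}[Main Theorem A]\label{thm:A}
The map $\ev_2$ is a surjection onto $(\Z/p)^{n(h,p)}$. It is bijective if $h^2<4p-3$, and $\kappa_h=0$ if and only if $2p-2>d^2$.
\end{thm}
\begin{proof}
Theorem \ref{thm:alpha} identifies the target of $\ev_2$. Proposition \ref{prop:J} gives surjectivity, and Proposition \ref{prop:inj} gives injectivity.

Suppose $2p-2>d^2$. Then $n(h,p)=0$, since $1+3+\dots+(2d-1)=d^2$. We also have $4p-3>h^2$. For $h\ge3$ this follows from $2d^2+1\ge h^2$, and for $h=2$ it follows from $p\ge5$. So $\kappa_h=0$.

Suppose $2p-2\le d^2$, so that $d\ge3$. By induction on $d\ge3$, the subset sums of $\{1,3,\dots,2d-1\}$ are all the integers in $[0,d^2]$ except $2$ and $d^2-2$. Since $p$ is odd, $2p-2$ is neither of these. So $n(h,p)>0$ and $\kappa_h\ne0$.
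\end{proof}

The equation $2p-1=h^2$ implies both $p>h+1$ and $2p-2>d^2$. Further new vanishing cases are $(h,p)=(4,7)$, $(5,11)$ and $(6,17)$. On the other side, $n(5,7)=n(6,11)=n(6,13)=1$, and $\kappa_8\cong(\Z/19)^3$ at $p=19$.

\section{A counterexample at height $4$ and prime $2$}
In this section $h=4$, $p=2$, the residue field is $\F=\F_{16}$, and $\omega$ and $\Omega^j$ are reduced modulo $2$. Determinant twists are trivial, so $\Omega^3\cong\omega^4$. Write $B^j\subset\Omega^j$ for the exact forms.

\subsection{An involution}
The element $-1\in G$ acts trivially on $\pi_*(E_4)/2$. Put $\bar G=G/\{\pm1\}$, choose $i\in G$ with $i^2=-1$, and let $\sigma$ be its image in $\bar G$. Let $F=\Q_2(i)$ and $\pi=i-1$. The centralizer $G'$ of $i$ in $G$ is the group of units of the maximal order in a quaternion algebra over $F$.

Every involution in $\bar G$ comes from a square root of $-1$. These are conjugate in $D^\times$, and hence in $G$, because the centralizer of $i$ contains a uniformizer of $D$. Two distinct commuting involutions would generate a quaternion subalgebra of $D$ over $\Q_2$. This is impossible, since $D$ would then be a tensor product of two quaternion algebras, while it has order $4$ in the Brauer group. So $\bar G$ has $2$-rank one and a single conjugacy class of involutions.

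We have $\cO_F^\times=\langle i\rangle\times(1+\pi^3\cO_F)$. Let $U\subset G'/\{\pm1\}$ consist of the elements whose reduced norm lies in the second factor. Since $i$ has reduced norm $-1$, the group $U$ has no $2$-torsion, and $U\times\langle\sigma\rangle$ has index $2$ in $G'/\{\pm1\}$.

For a profinite $\F_2[[\bar G]]$-module $M$, put $\mathsf T(M)=\ker(1+\sigma)/\mathrm{im}(1+\sigma)$. Let $\hat H^*(M)$ be the hypercohomology of $U$ in the periodic complex $(M,1+\sigma)$. There is a natural map $H^*(U\times\langle\sigma\rangle;M)\to\hat H^*(M)$, which is bijective in high degrees. There is also a spectral sequence with finitely many columns,
\begin{equation}\label{eq:tate}
E_2^{s,t}=H^s(U;\mathsf T(M))\Longrightarrow\hat H^{s+t}(M).
\end{equation}

\begin{lem}\label{lem:brown}
If $H^*(G;M)=0$, then $\hat H^*(M)=0$.
\end{lem}
\begin{proof}
The lowest nonzero group $H^s(\bar G;M)$ would survive in the Hochschild--Serre spectral sequence for $\{\pm1\}$. So $H^*(\bar G;M)=0$. By Brown's formula for profinite groups of rank one \cite{Sche,Sym}, the centralizer of $\sigma$ has the same cohomology as $\bar G$ in high degrees. Vanishing in high degrees passes to subgroups of index $2$, by the sequence $0\to M\to\mathrm{Ind}\,M\to M\to0$. We reach $U\times\langle\sigma\rangle$ in at most two such steps.
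\end{proof}

For $g\in G$, let $t(g)\in\omega$ be the coefficient of $x^2$ in the corresponding strict isomorphism of formal group laws. This is a cocycle, and $t(-1)=v_1$. Put $t=t(i)$, so that $t+\sigma t=v_1$. Choose a generator $u$ of $\omega$ and set
\[a=t/u,\qquad b=\sigma a,\qquad q=\sigma u/u,\qquad y=ab.\]
The following coordinates are a case of the description of finite group actions in \cite{BHSZ}. We include a direct proof.

\begin{lem}\label{lem:coord}
We have $A=\F[[a,b,q-1]]$, where $\sigma$ exchanges $a$ and $b$ and inverts $q$. Hence $\mathsf T(A)=\F[[y]]$.
\end{lem}
\begin{proof}
The fixed scheme of $\sigma$ classifies deformations in characteristic $2$ of a formal $\cO_F$-module of height $2$. It is therefore $\mathrm{Spf}\,\F[[\pi,w]]/(\pi^2)$, with $[\pi](x)=\pi x+wx^2+\cdots$ \cite[\S12]{GH}. On it, $q-1$ is a unit times $\pi$, and $a$ is a unit times $w$ modulo $\pi$. The coefficient $v_1/u$ of $x^2$ in $[2](x)$ becomes a multiple of $\pi w$. So $a$, $q-1$ and $v_1/u=a+qb$ form a basis of $\m/\m^2$.

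The monomials in $a$ and $b$ other than the $y^n$ are permuted freely by $\sigma$. The ring $\F[[q-1]]$ has the topological basis consisting of $1$ and the pairs $q^{\pm1}(q+q^{-1})^n$, $n\ge0$. This gives $\mathsf T(A)$.
\end{proof}

\subsection{The Cartier operator}
\begin{lem}\label{lem:cartier}
The Cartier operator is not surjective on $\hat H^2(\Omega^3)$. In particular $\hat H^*(B^3)\ne0$.
\end{lem}
\begin{proof}
The form $\theta=da\wedge db\wedge dq/q$ is $\sigma$-invariant and generates $\Omega^3$. So $\mathsf T(\Omega^3)=\F[[y]]\theta$, with $\mathcal C(y^{2n})\theta$ understood via
\[\mathcal C(y^{2n}\theta)=0,\qquad\mathcal C(y^{2n+1}\theta)=y^n\theta.\]
Thus $\theta\mapsto dy$ identifies $\mathsf T(\Omega^3)$ with $\Omega^1_{\F[[y]]}$, compatibly with Cartier operators. It is the only such $\F[[y]]$-linear isomorphism, since multiplication by a unit $f$ commutes with $\mathcal C$ only if $f=f^2$. Hence it is $U$-equivariant.

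We claim that every $U$-invariant form in $\Omega^1_{\F[[y]]}$ is exact. The ring $A'=A/(v_1,q-1)$ is the deformation ring of the formal $\cO_F$-module modulo $\pi$. It equals $\F[[w]]$, where we may take $w=a=b$. The map $y\mapsto w^2$ identifies $\F[[y]]$ equivariantly with the squares in $A'$. So it suffices to prove the claim for $A'$.

Over $A'$, the series $[\pi](x)$ is a unit times $x^2(x^2-f)$, where $f$ is a uniformizer. Over $\F((w))$, the non-identity component of $\cG[\pi]$ is therefore a nontrivial torsor under the kernel of Frobenius. That kernel is $\alpha_2$, because $v_1=0$. The identification is canonical, because the leading coefficient of $[\pi]$ is a $G'$-invariant trivialization of $\omega$. We obtain a nonzero invariant class in
\[H^1_{\rm fppf}(\F((w));\alpha_2)=\F((w))/\F((w))^2.\]
Its differential is a nonzero invariant exact form.

Any other invariant form is a multiple of this one by an element of $\F((w))^U$. The generic formal $\cO_F$-module has height one, so only elements of $\cO_F^\times$ act trivially on $A'$. Thus $U$ acts through an infinite group. Since $\F((w))$ is finite over any closed subfield strictly containing $\F$, we get $\F((w))^U=\F$. This proves the claim, so $\mathcal C$ is zero on $\mathsf T(\Omega^3)^U$.

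Now consider the cocycle $\gamma(g)=t(g)^2+v_1t(g)$. It is unchanged when $g$ is replaced by $-g$, so it defines a class $\gamma\in H^1(\bar G;\omega^2)$. We have $\gamma(\sigma)=t\cdot\sigma t=y\,u\,\sigma u$. Hence $\gamma^2\in H^2(\bar G;\omega^4)$ restricts to the nonzero element $y^2(u\,\sigma u)^2$ of $\mathsf T(\omega^4)\cong\mathsf T(\Omega^3)$. Every class in $\hat H^2(\Omega^3)$ restricts into $\mathsf T(\Omega^3)^U$, where $\mathcal C=0$. So $\gamma^2$ is not in the image of $\mathcal C$. Finally, $B^3$ is the kernel of the surjection $\mathcal C\colon\Omega^3\to\Omega^3$.
\end{proof}

\begin{lem}\label{lem:derham}
If $\hat H^*(B^1)=0$, then $\hat H^*(B^3)=0$.
\end{lem}
\begin{proof}
Let $\wt\Omega^j=\Omega^j\oplus(du/u)\wedge\Omega^{j-1}$ be the forms of internal degree zero on $A[u^{\pm1}]$. Let $\wt Z^j$ and $\wt B^j$ be the closed and exact ones. Contraction with the Euler vector field and the Cartier operator give equivariant exact sequences
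\[0\to B^j\to\wt B^j\to B^{j-1}\to0,\qquad0\to\wt B^j\to\wt Z^j\to\wt\Omega^j\to0.\]
In particular $\wt B^1=B^1$ and $\wt B^4\cong B^3$. The involution $\sigma$ freely permutes the basis $da$, $db$, $du/u$, $d(\sigma u)/\sigma u$ of $\wt\Omega^1$, and also its triple products. So $\mathsf T$ and $\hat H^*$ vanish on $\wt\Omega^1$ and $\wt\Omega^3$.

By hypothesis, $\hat H^*$ then vanishes successively on $\wt Z^1$, on $\wt B^2=\wt\Omega^1/\wt Z^1$, and on $B^2$. The cokernel of the inclusion $\iota\colon B^3\to\wt Z^3$ is an extension of $\wt\Omega^3$ by $B^2$. Hence $\iota$ is an isomorphism on $\hat H^*$.

On the other hand, $\mathsf T(\iota)=0$. Indeed, $\iota$ factors through $\Omega^3$, and
\[f(y)\theta=(1+\sigma)\bigl(f(y)\,da\wedge db\wedge du/u\bigr),\]
where the form in parentheses is closed. So $\iota$ strictly raises the filtration of \eqref{eq:tate}.

The sequence $0\to\wt Z^3\to\wt\Omega^3\to B^3\to0$ gives a connecting map $\partial\colon\hat H^*(B^3)\to\hat H^{*+1}(\wt Z^3)$. It is an isomorphism on $E_2$-pages, hence a filtered isomorphism. Thus $\partial^{-1}\iota$ is a bijection of $\hat H^*(B^3)$ that strictly raises a finite filtration, and $\hat H^*(B^3)=0$.
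\end{proof}

\begin{thm}[Main Theorem C]\label{thm:C}
Every form of the Chromatic Vanishing Conjecture fails at height $4$ and prime $2$.
\end{thm}
\begin{proof}
Otherwise $H^*(G;\m)=0$ by Lemma \ref{lem:forms}. The exact sequence
\[0\to\m\xrightarrow{f\mapsto f^2}\m\xrightarrow{d}B^1\to0\]
then gives $H^*(G;B^1)=0$. Lemmas \ref{lem:brown} and \ref{lem:derham} imply $\hat H^*(B^3)=0$, which contradicts Lemma \ref{lem:cartier}.
\end{proof}

\end{document}
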